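\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools}
\usepackage{enumitem}
\usepackage[margin=26mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\R}{\mathbb R}

\title[Dimension-free sectional--scalar pinching]
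{Dimension-Free Sectional--Scalar Curvature Pinching\\ and the Rank One Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $\Lambda\ge1$ there is an $\varepsilon>0$, independent of the dimension, with the following property. A closed, simply connected Riemannian manifold with $1\le\sec\le\Lambda$ and normalized scalar curvature at most $1+\varepsilon$ is homeomorphic to a sphere, is homotopy equivalent to a complex projective space, or has the integral cohomology ring of a quaternionic projective space. In odd dimensions this is a sphere theorem that allows arbitrarily weak sectional pinching. Earlier sectional--scalar theorems, which need no upper bound $\Lambda$, require $\varepsilon=O(1/n)$ in dimension $n$, as does Yau's pinching problem. The proof uses a Bochner formula on geodesic spheres to construct a substitute for the Hopf map.
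\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Must the coefficient in a sectional--scalar pinching theorem tend to one as the dimension grows? For a Riemannian manifold $(M^n,g)$, let $K_{\min}(x)$ be the least sectional curvature at $x$, and let
\[
S_0(x)=\frac{\Scal_g(x)}{n(n-1)}
\]
be the mean sectional curvature there. Yau \cite[Problem~12]{Yau} asked for analogues of the quarter-pinched sphere theorem in which $S_0$ takes the place of the largest sectional curvature. In its usual form the problem predicts that a closed, simply connected manifold with $K_{\min}>\frac{n-1}{n+2}S_0$ is a sphere. The Fubini--Study metric gives equality.

Gu and Xu \cite{GX} proved a sphere theorem with the coefficient $n(n-1)/(n^2-n+6)$. Li \cite{Li} and Ge \cite{Ge} lowered it to $n(n-1)/(n^2-n+12)$. At Yau's coefficient, Xu and Gu \cite{XG} settled the Einstein case and Ge \cite{Ge} proved $b_2=0$. Li, Matinpour and Petersen \cite{LMP} and Zhang \cite{Zhang} then proved that the real cohomology vanishes in all intermediate degrees. Zhang also obtained smaller coefficients when the degree or the dimension is odd. In degrees $2,\dots,n-2$, all these coefficients are $1-O(1/n)$.

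We show that a coefficient independent of $n$ determines the integral cohomology, once the ratio of the sectional curvatures is bounded by any fixed number.

\begin{theorem}[Dimension-free pinching]\label{thm:main}
For every $\Lambda\ge1$ there is $\varepsilon(\Lambda)>0$ with the following property. Let $(M^n,g)$ be a closed, simply connected Riemannian manifold of any dimension $n\ge2$ such that
\begin{equation}\label{eq:hyp}
1\le\sec\le\Lambda,\qquad S_0\le1+\varepsilon(\Lambda)
\end{equation}
everywhere. Then one of the following holds:
\begin{enumerate}
\item $M$ is homeomorphic to $S^n$;
\item $M$ is homotopy equivalent to $\mathbb{CP}^{n/2}$;
\item $M$ has the integral cohomology ring of $\mathbb{HP}^{n/4}$.
\end{enumerate}
\end{theorem}

The standard metrics on $\mathbb{CP}^{n/2}$ and $\mathbb{HP}^{n/4}$ have $1\le\sec\le4$, and their values of $S_0$ are $(n+2)/(n-1)$ and $(n+8)/(n-1)$. Hence all three alternatives occur for every $\Lambda\ge4$. In odd dimensions only the first is possible.

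\begin{corollary}[Sphere theorem]\label{cor:sphere}
Let $(M^n,g)$ be closed and simply connected, and suppose \eqref{eq:hyp} holds. If $n$ is odd, or if $b_4(M)=0$, then $M$ is homeomorphic to $S^n$.
\end{corollary}

In particular, let $\delta>0$ and $A>0$ be arbitrary. In every sufficiently large odd dimension, a closed, simply connected, $\delta$-pinched manifold with $\min K_{\min}\ge(1-A/n)\max S_0$ is a sphere. Yau's coefficient corresponds to $A=3$. The same improvement applies to vanishing in odd degrees; compare \cite[Theorem~1.2 and Corollary~1.7]{Zhang}.

\begin{corollary}[Vanishing in odd degrees]\label{cor:odd}
Let $(M^n,g)$ be closed and connected, and suppose \eqref{eq:hyp} holds. Then $H^p(M;\R)=0$ for every odd $p<n$, and the integral cohomology of the universal cover has no torsion. If $n$ is even, then $\chi(M)>0$.
\end{corollary}

The hypothesis \eqref{eq:hyp} gives no sign to the Weitzenb\"ock endomorphisms or to the isotropic curvature. Let $I$ be the tensor of constant curvature one, and let $E_J$ be the tensor with sectional curvatures $3\langle JX,Y\rangle^2$, where $J$ is an orthogonal complex structure on a subspace, extended by zero. Then $I+3E_J$ has $1\le\sec\le10$ and $S_0\le1+9/(n-1)$. For each $2\le p\le n-2$ and a suitable $J$, its Weitzenb\"ock endomorphism on $p$-forms has a negative eigenvalue \cite[Lemma~2.8]{Zhang}, and it has negative isotropic curvatures \cite[Section~3]{Ge}. The theorems of Berger \cite{Berger} and of Abresch and Meyer \cite{AM} reach conclusions like those of Theorem~\ref{thm:main} for $\Lambda$ very close to $4$, without a scalar curvature hypothesis.

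Theorem~\ref{thm:main} does not settle Yau's problem. It needs the upper bound $\Lambda$, and its pinching is global rather than pointwise.

The proof works with maps $S^{n-1}\to M$ and measures their distances in $L^2$. For an orthonormal frame $u$ at $x$, call $w\mapsto\exp_x(\frac\pi2uw)$ the equator of $u$. A Bochner formula on $S^{n-1}$ shows that, for a suitable $x$, no Lipschitz family of paths from a point to this equator is much shorter than $\pi/2$. Rauch comparison provides such a family of length about $\pi/2$ from every nearby point. Near equality then forces the equator to stay almost fixed under parallel transport of $u$. Geodesics leaving the equator along an almost parallel field refocus at time $\pi/2$. This defines a map to $M$ from the unit sphere in a space of almost parallel fields. For a projective space this construction approximates the Hopf map. In general we prove that its homotopy fiber has homology in only finitely many degrees.

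Several ingredients have predecessors. Almost flat connections were used for sphere theorems by Ruh \cite{Ruh}. Immersed geodesic spheres replace injectivity radius estimates in Gromov's proof of the sphere theorem \cite{Esch}. Recognizing projective spaces through fibrations of spheres goes back to Browder \cite{Browder}; see \cite{Dur} for a use in pinching. Concentration of measure was proposed as a tool in positive curvature in \cite{Mem}, although we use no result of that preprint.

Section~\ref{sec:prelim} contains two algebraic estimates and our conventions. Section~\ref{sec:framed} proves the length estimate, and Section~\ref{sec:equator} proves the invariance of the equator. Section~\ref{sec:hopf} constructs the map from a sphere. Section~\ref{sec:top} completes the proofs of the results above. Section~\ref{sec:open} describes what remains open.

\section{Preliminaries}\label{sec:prelim}

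Our sign convention is $\Rm(X,Y,Z,W)=\langle R(X,Y)W,Z\rangle$. For a tensor or a linear map, $|\cdot|$ is the Hilbert--Schmidt norm and $|\cdot|_{\rm op}$ is the operator norm. The letter $C$ denotes constants that depend only on $\Lambda$. By polarization, a curvature tensor with $|\sec|\le\Lambda$ is bounded by $C$ on quadruples of unit vectors.

\subsection{Two estimates under nonnegative sectional curvature}

\begin{lemma}\label{lem:alg}
Let $E$ be an algebraic curvature tensor on $\R^n$ with $0\le\sec(E)\le\Lambda$. For every unit vector $v$ and every endomorphism $L$,
\begin{align}
\sum_{i,j,k}E(v,e_i,e_j,e_k)^2&\le\tfrac43\Lambda\Scal(E),\label{eq:alg1}\\
\sum_{i,j}E(e_i,e_j,Le_i,Le_j)&\ge-\tfrac43|L|_{\rm op}^2\Scal(E).\label{eq:alg2}
\end{align}
\end{lemma}

\begin{proof}
Put $t_{ijk}=E(v,e_i,e_j,e_k)$. The Bianchi identity gives $|t|^2=2\sum t_{ijk}t_{jik}$. The symmetric forms $B_k$ with entries $\frac12(t_{ijk}+t_{jik})$ therefore satisfy $\sum_k|B_k|^2=\frac34|t|^2$. For a unit vector $x$, the Cauchy--Schwarz inequality for the Jacobi form of $x$ gives
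\[
B_k(x,x)^2=E(v,x,e_k,x)^2\le\Lambda E(e_k,x,e_k,x).
\]
Summing over an eigenbasis of $B_k$ gives $|B_k|^2\le\Lambda\Ric(E)(e_k,e_k)$. This proves \eqref{eq:alg1}.

Let $d(L)$ be the left side of \eqref{eq:alg2}, and write $L=B+A$ with $B$ symmetric and $A$ skew. Pair symmetry gives $d(L)=d(L^*)$, so $d(L)=d(B)+d(A)$. In an eigenbasis of $B$,
\[
d(B)=\sum_{i,j} b_ib_jE_{ijij}\ge-|L|_{\rm op}^2\Scal(E).
\]
For a standard Gaussian vector $x$, the expectation of $E(x,Ax,x,Ax)\ge0$ is
\[
\sum_{i,j}E(e_i,Ae_i,e_j,Ae_j)+\sum_{i,j}E(e_i,Ae_j,e_j,Ae_i)+\sum_j\Ric(E)(Ae_j,Ae_j).
\]
The second sum is $d(A)$ because $A$ is skew. The first is then $2d(A)$ by the Bianchi identity. Hence $3d(A)\ge-|L|_{\rm op}^2\Scal(E)$.
\end{proof}

The last step is a form of the fourth-moment averaging used in \cite{LMP,Zhang}.

\subsection{Short paths}

Let $M$ be closed with $1\le\sec\le\Lambda$. By the Jacobi equation, geodesics of bounded length and parallel frames along them are Lipschitz functions of their initial data. The constants do not depend on $n$ when frames are measured in the operator norm.

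We have no lower bound for the injectivity radius, so we work in the balls $B_r(x)\subset T_xM$. For $r$ below a constant depending only on $\Lambda$, the map $\exp_x$ is a local diffeomorphism on $B_r(x)$, and it multiplies lengths by factors in $[\frac12,1]$. With the pulled-back metric the ball is convex, and weighted centers of mass in it exist and are unique.

A path from $x$ is \emph{$r$-short} if it lifts to a path in $B_r(x)$ starting at the origin. We say \emph{short} when $r$ is a sufficiently small constant depending only on $\Lambda$. The endpoint of the lift is the \emph{chord} of the path, and we identify it with the corresponding geodesic. We use the following standard consequences of Rauch comparison; see \cite{Karcher} and \cite[Chapters~6 and~8]{BK}.
\begin{enumerate}[label=(S\arabic*)]
\item The reverse of an $r$-short path and the concatenation of two such paths are $Cr$-short. The chord of a concatenation depends only on the two chords, and its length is at most the sum of their lengths.
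\item Chords depend continuously on short paths. They are therefore unchanged by homotopies through short paths with fixed ends. In a connected family of short loops, all chords vanish if one does. In a smooth family, the covariant derivative of the chord is at most $C$ times the sum of the speeds of the endpoints.
\item Let $|v|,|v'|\le r$. The path that follows $v$ and then the parallel translate of $v'$ has chord within $Cr^3$ of $v+v'$.
\end{enumerate}

\subsection{Asymptotic notation}

In Sections~\ref{sec:framed}--\ref{sec:top}, $M$ is a member of a sequence of closed, simply connected manifolds such that
\begin{equation}\label{eq:seq}
n\to\infty,\qquad 1\le\sec\le\Lambda,\qquad \max_M\Scal(E)=o(n^2),\qquad E:=\Rm-I.
\end{equation}
Points, frames and maps are also sequences. The symbols $O(1)$ and $o(1)$ refer to this sequence, and we discard finitely many terms when necessary. An estimate proved for all sequences of choices is uniform in the choices, since we may make a nearly worst choice in each term.

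Let $\Sigma\subset\R^n$ be the unit sphere and $m=n-1$. Unmarked integrals are over $\Sigma$, with respect to its invariant probability measure. We write $\|X\|_2$ for the $L^2$ norm of a function or section. For a bundle-valued one-form on $\Sigma$ we use the normalized norm
\[
\|\alpha\|^2=\frac1m\int|\alpha|^2 .
\]
The inclusion $\iota:T_w\Sigma\to\R^n$ has $\|\iota\|=1$. For a map $h$ from $\Sigma$ to a Euclidean space, the Poincar\'e inequality reads
\begin{equation}\label{eq:poincare}
\Bigl\|h-\int h\Bigr\|_2\le\|dh\|.
\end{equation}

\section{Framed spheres and a length estimate}\label{sec:framed}

\subsection{The radius of a framed sphere}

Let $f:\Sigma\to M$ be smooth. A \emph{framing} of $f$ is a smooth family of linear isometries $U(w):\R^n\to T_{f(w)}M$. Set
\[
\theta=U^{-1}df,\qquad \omega=U^{-1}\nabla U,\qquad \phi(U)=\frac1m\int\langle\theta,\iota\rangle .
\]
The \emph{radius} $\rad(U)$ is the arcsine of the point of $[-1,1]$ nearest to $\phi(U)$. In the unit sphere, a geodesic sphere of radius $t\le\pi/2$ with its radially parallel framing has $\rad(U)=t$.

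\begin{definition}
A framing is \emph{almost parallel} if $\int|\omega|^2=o(n^2)$. A homotopy $f_t:\Sigma\to M$, piecewise smooth in $t\in[0,T]$ with $T=O(1)$, is \emph{tame} if, uniformly in $t$,
\[
\max|\dot f_t|=O(1),\qquad df_t=\alpha_t+\beta_t,\qquad \sup|\alpha_t|_{\rm op}=O(1),\qquad\|\beta_t\|=o(1).
\]
Its \emph{length} is $\int_0^T\|\dot f_t\|_2\,dt$. Its \emph{tracks} are the paths $t\mapsto f_t(w)$.
\end{definition}

Let $\alpha$ be a one-form with values in $f^*TM$, and let indices refer to an orthonormal frame of $T\Sigma$. Integration by parts and the Ricci identity give the Bochner formula
\begin{equation}\label{eq:bochner}
\int\Bigl(|\dv\alpha|^2-\sum_{i,j}\langle\nabla_i\alpha_j,\nabla_j\alpha_i\rangle\Bigr)
=\int\Bigl((m-1)|\alpha|^2-\sum_{i,j}\Rm(df_i,df_j,\alpha_i,\alpha_j)\Bigr).
\end{equation}

\begin{proposition}[The length estimate]\label{prop:length}
Let $f_t$ be a tame homotopy, and let $U_t$ be the parallel transport along its tracks of an almost parallel framing $U_0$. Then $U_t$ is almost parallel, and for $a\le b$,
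\[
|\rad(U_b)-\rad(U_a)|\le\int_a^b\|\dot f_t\|_2\,dt+o(1).
\]
\end{proposition}

\begin{proof}
We have $\dot\omega=U^{-1}R(\dot f,df)U$. The linear map $X\mapsto R(\dot f,X)$ has Hilbert--Schmidt norm $o(n)$ by \eqref{eq:alg1}, since $I$ contributes only $O(\sqrt n)$. It also satisfies $|R(\dot f,X)|\le O(\sqrt n)|X|$. Apply the first bound to the bounded part of $df$ and the second to the remainder. This gives $\int|\dot\omega|^2=o(n^2)$, so $U_t$ is almost parallel.

Put $\alpha=U\iota$ and $H=-\frac1m\dv\alpha$. Then
\begin{equation}\label{eq:first}
\nabla_i\alpha_j=U\bigl(\omega(e_i)e_j-\delta_{ij}w\bigr),\qquad
\dot\phi=\frac1m\int\langle\nabla\dot f,\alpha\rangle=\int\langle\dot f,H\rangle .
\end{equation}
In particular $\int|\nabla\alpha|^2=o(n^2)$. We estimate the curvature term in \eqref{eq:bochner}. The tensor $I$ contributes at least
\[
\int\bigl(\langle\theta,\iota\rangle^2-|\theta|^2\bigr)\ge m^2\phi^2-O(n).
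\]
For $E$, apply \eqref{eq:alg2} to the bounded part of $\theta$, extended by zero on $w$. The terms containing the remainder are controlled by
\[
\Bigl|\sum_{i,j}E(e_i,e_j,Le_i,L'e_j)\Bigr|\le Cn|L||L'|.
\]
Thus $E$ contributes at least $-o(n^2)$. Dividing \eqref{eq:bochner} by $m^2$, we find $\eta=o(1)$ such that
\[
\|H\|_2^2+\phi^2<(1+\eta)^2\qquad\text{for all }t.
\]
By \eqref{eq:first}, the derivative of $\arcsin(\phi/(1+\eta))$ is at most $\|\dot f\|_2$ in absolute value. This function differs from $\rad(U_t)$ by $o(1)$.
\end{proof}

The radius depends little on the framing, up to a constant rotation.

\begin{lemma}\label{lem:gauge}
Let $U,U'$ be almost parallel framings of a map with $\|df\|=O(1)$. There is a constant $Q\in O(n)$ with $\phi(U'Q)=\phi(U)+o(1)$.
\end{lemma}

\begin{proof}
The map $h=U'^{-1}U$ satisfies $|dh|\le|\omega|+|\omega'|$, so $\|dh\|^2=o(n)$. By \eqref{eq:poincare}, some value $Q$ of $h$ satisfies $\int|h-Q|^2=o(n)$. Hence
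\[
|\phi(U)-\phi(U'Q)|\le\|df\|\,\|(h-Q)\iota\|=o(1).\qedhere
\]
\end{proof}

\subsection{The equality case along geodesics}

\begin{lemma}\label{lem:equality}
Let $f_t=\exp_{f_0}(tV)$ for $0\le t\le\pi/2$, where $\max|V|=O(1)$ and $\||V|-1\|_2=o(1)$. Let $U_t$ be a framing that is parallel in $t$, and let $y$ be $\sin$ or $\cos$. Put
\[
D(t)=\theta_t-y(t)\iota,\qquad \mu(t)=\frac1m\int\Ric(E)(\dot f_t,\dot f_t),
\]
and suppose $\|D(0)\|+\|\dot D(0)\|=o(1)$. The following are equivalent:
\begin{enumerate}[label=\rm(\alph*)]
\item $\int_0^{\pi/2}\mu\,dt=o(1)$;
\item $\|D(t)\|+\|\dot D(t)\|=o(1)$ uniformly in $t$;
\item $\phi(U_t)\ge y(t)-o(1)$ uniformly in $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the framing $U_t$, the Jacobi operator is $\Id+\mathsf E+\mathsf N$. Here $\mathsf E\ge0$ is the Jacobi operator of $E$, and $\mathsf N=(|v|^2-1)\Id-v\otimes v$ with $v=U^{-1}\dot f$. Both have bounded operator norm. Moreover,
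\[
\|\mathsf N\iota\|=o(1),\qquad\|\mathsf E\iota\|^2\le O(1)\mu,\qquad \frac1m\int\langle\mathsf E\iota,\iota\rangle=\mu+o(1).
\]
The Jacobi equation becomes
\begin{equation}\label{eq:jacobi}
\ddot D+(\Id+\mathsf E+\mathsf N)D=-y(\mathsf E+\mathsf N)\iota .
\end{equation}
Gronwall's inequality gives
\begin{equation}\label{eq:gronwall}
\|D(t)\|+\|\dot D(t)\|\le O(1)\int_0^ty\sqrt\mu\,ds+o(1).
\end{equation}
Thus (a) implies (b). Clearly (b) implies (c).

Assume (c) and put $\psi=\phi(U_t)-y$. Pairing \eqref{eq:jacobi} with $\iota$ gives
\begin{equation}\label{eq:psi}
\ddot\psi+\psi\le-y\mu+O(1)\sqrt\mu\,\|D\|+o(1).
\end{equation}
Suppose $\int_0^a\mu\,dt=o(1)$ for a fixed $a\in[0,\pi/2)$. Fix $b>a$ with $b-a\le\frac12(\frac\pi2-a)$, and put $G(t)^2=\sin(b-t)y(t)\mu(t)$ with $G\ge0$. For $a\le s\le t\le b$ we have $y(s)\le2y(t)$ and $\sin(b-t)\le\sin(b-s)$. Therefore
\[
\sin(b-t)\sqrt{\mu(t)}\,y(s)\sqrt{\mu(s)}\le\sqrt2\,G(t)G(s).
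\]
Multiply \eqref{eq:psi} by $\sin(b-t)$, integrate over $[0,b]$, and use \eqref{eq:gronwall}. We obtain
\[
-o(1)\le\psi(b)\le-\int_a^bG^2dt+A\Bigl(\int_a^bG\,dt\Bigr)^2+o(1),
\]
where the constant $A$ does not depend on $a,b$. If also $b-a\le1/(2A)$, then $\int_a^bG^2dt=o(1)$. The function $\mu$ is bounded and its weight in $G^2$ is positive on $(a,b)$, so $\int_0^b\mu\,dt=o(1)$. Starting from $a=0$, finitely many such steps pass any fixed number less than $\pi/2$. Since $\mu$ is bounded, (a) follows.
\end{proof}

\subsection{Good points and equators}

Let $u:\R^n\to T_xM$ be an orthonormal frame. The geodesics $\gamma_w(t)=\exp_x(tuw)$, $0\le t\le\pi/2$, form a tame homotopy, which we call the \emph{radial homotopy} of $u$. It ends at the \emph{equator}
\[
\Pi_u(w)=\exp_x\bigl(\tfrac\pi2uw\bigr).
\]
With the framing obtained by parallel transport of $u$, it satisfies the hypotheses of Lemma~\ref{lem:equality} for $y=\sin$. We call $x$ \emph{good} if the equivalent conditions of that lemma hold. By (a), this does not depend on $u$.

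Good points exist. Indeed, the mean of $\Ric(E)(v,v)$ over the unit tangent bundle is $o(n)$, and the geodesic flow preserves Liouville measure. The mean over $x\in M$ of the integral in (a) is therefore $o(1)$.

\begin{corollary}\label{cor:minimal}
Let $u$ be a frame at a good point, and consider a tame homotopy from a constant map $x'$ to $\Pi_u$. There is a frame at $x'$ whose parallel transport along the homotopy has final radius $\pi/2-o(1)$. In particular, the homotopy has length at least $\pi/2-o(1)$.
\end{corollary}

\begin{proof}
A constant framing of a constant map has $\omega=0$ and radius zero. By Proposition~\ref{prop:length}, the radial homotopy and the given homotopy both produce almost parallel framings of $\Pi_u$. The first framing has $\phi=1+o(1)$. Multiplication by a constant $Q\in O(n)$ commutes with parallel transport, so Lemma~\ref{lem:gauge} gives the required frame. The length bound follows from Proposition~\ref{prop:length}.
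\end{proof}

\section{Invariance of the equator under parallel transport}\label{sec:equator}

Fix $\tau_0=\pi/(2k_0)$, where $k_0$ is a sufficiently large integer depending only on $\Lambda$. Let $u$ be a frame at $x$, and let $\xi\in\R^n$ with $|\xi|\le\tau_0$. Let $u^\sigma$ be the parallel transport of $u$ along $\sigma\mapsto\exp_x(\sigma u\xi)$, $0\le\sigma\le1$. Write $u'=u^1$, and let $x'$ be its base point. For each $w$, the path $\sigma\mapsto\Pi_{u^\sigma}(w)$ has length at most $C|\xi|$. Denote its chord by $V(w)$. By (S2),
\begin{equation}\label{eq:V}
\Pi_{u'}=\exp_{\Pi_u}V,\qquad |V|\le C|\xi|,\qquad|\nabla V|_{\rm op}\le C .
\end{equation}

\begin{proposition}[Invariance of the equator]\label{prop:equator}
If $x$ is good, then $x'$ is good and $\|V\|_2=o(1)$.
\end{proposition}

\begin{proof}
Fix an integer $k\ge k_0$ and put $\tau=\pi/(2k)$. We prove that if $|\xi|\le\tau$, then $x'$ is good and
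\begin{equation}\label{eq:step}
\|V\|_2\le C\tau^2+o(1),
\end{equation}
where $C$ does not depend on $k$. This suffices. For $|\xi|\le\tau_0$ and any fixed $j$, divide the geodesic into $j$ equal parts and apply \eqref{eq:step} successively with $k=jk_0$. By (S1), $\|V\|_2\le C\tau_0^2/j+o(1)$, and $j$ is arbitrary.

\medskip\noindent\textbf{1. A family of paths from $x'$ to $\Pi_u$.}
Write $\xi=sa$ with $|a|=1$ and $0\le s\le\tau$. Use longitude $t$ and latitude $h$ on the unit two-sphere. The geodesic from $(0,s)$ to $(\pi/2,0)$ has length $\pi/2$. Divide it into arcs of length $\tau$ by points $(t_j,h_j)$, $0\le j\le k$. Let $U_t(w)$ be the parallel transport of $u$ along $\gamma_w$, and map this geodesic to $M$ by
\begin{equation}\label{eq:strip}
(t,h)\longmapsto\exp_{\gamma_w(t)}\bigl(hU_t(w)a\bigr).
\end{equation}
Let $z_j(w)$ be the image of $(t_j,h_j)$, so that $z_0=x'$ and $z_k=\Pi_u$. Let $v_j(w)$ be the chord of the image arc from $z_j(w)$ to $z_{j+1}(w)$.

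If $a\perp w$, the second Rauch comparison theorem \cite[Chapter~1]{CE} shows that \eqref{eq:strip} does not increase lengths. In general there is a unit vector $a_w\perp w$ with $|a-a_w|\le2|\langle a,w\rangle|$. Replacing $a$ by $a_w$ moves each $z_j(w)$ by at most $s|a-a_w|$. Since $\int\langle a,w\rangle^2=1/n$, we get
\begin{equation}\label{eq:segments}
|v_j(w)|\le\tau\bigl(1+4|\langle a,w\rangle|\bigr),\qquad\|v_j\|_2\le\tau+o(1).
\end{equation}
The derivatives $dz_j$ and $\nabla v_j$ have bounded operator norm. Hence the broken geodesics $c_w$ with segments $v_0(w),\dots,v_{k-1}(w)$ form a tame homotopy from $x'$ to $\Pi_u$. We parametrize them so that $c_w(j\tau)=z_j(w)$.

\medskip\noindent\textbf{2. The corners are small.}
For $0<j<k$, let $v_j^-$ be the parallel translate of $v_{j-1}$ to $z_j$ along its own geodesic. Replace the two segments at $z_j$ by the chord of their concatenation. This chord has length at most $|v_j+v_j^-|$, because $\exp_{z_j}$ does not increase the length of the straight segment from $-v_j^-$ to $v_j$. The new homotopy is tame. Corollary~\ref{cor:minimal} and \eqref{eq:segments} give $\|v_j+v_j^-\|_2\ge2\tau-o(1)$. By the parallelogram law,
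\begin{equation}\label{eq:corners}
\|v_j-v_j^-\|_2=o(1).
\end{equation}

Now straighten the corners in the order $j=k-1,\dots,1$. At the $j$-th stage the part of the path after $z_j$ is a geodesic, and we change its initial vector linearly from $v_j$ to $v_j^-$. Its endpoint moves along
\[
\sigma\longmapsto\exp_{z_j}\bigl((k-j)((1-\sigma)v_j+\sigma v_j^-)\bigr).
\]
By \eqref{eq:corners}, this gives a tame homotopy of length $o(1)$ between $\Pi_u$ and $\exp_{x'}(\frac\pi2W)$, where $W=v_0/\tau$. We have $\|W\|_2\le1+o(1)$.

\medskip\noindent\textbf{3. The point $x'$ is good.}
Apply Corollary~\ref{cor:minimal} to $\exp_{x'}(tW)$, $0\le t\le\pi/2$, followed by the homotopy just constructed. Let $\hat u$ be the resulting frame at $x'$, and let $\hat U_t$ be its parallel transport. The length remaining after time $t$ is at most $\pi/2-t+o(1)$. Proposition~\ref{prop:length} therefore gives
\[
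\phi(\hat U_t)\ge\sin t-o(1).
\]
This function vanishes at $t=0$, and its second derivative is $O(1)$ by the Jacobi equation. Its derivative at zero is thus at least $1-o(1)$. By \eqref{eq:first}, that derivative is $\int\langle W,\hat uw\rangle$. Hence
\[
\|W-\hat uw\|_2=o(1).
\]

Linear interpolation between $W$ and $\hat uw$ now joins $\Pi_{\hat u}$ to $\Pi_u$ by a tame homotopy of length $o(1)$. We may therefore repeat the preceding paragraph with $\hat uw$ in place of $W$. We obtain a frame $\check u$ with $\|\hat uw-\check uw\|_2=o(1)$ whose transport along the radial homotopy of $\hat u$ has $\phi\ge\sin t-o(1)$. In this framing $\theta_0=0$ and $\dot\theta_0=\check u^{-1}\hat u\,\iota$. Since $|\hat u-\check u|^2=n\|\hat uw-\check uw\|_2^2=o(n)$, we have $\|\dot\theta_0-\iota\|=o(1)$. The implication from (c) to (a) in Lemma~\ref{lem:equality} shows that $x'$ is good.

\medskip\noindent\textbf{4. The displacement of the equator.}
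Spherical trigonometry gives $\sin h_1=\sin s\cos\tau$ and $\tan t_1=\tan\tau/\cos s$. Thus $|h_1-s|+|t_1-\tau|\le C\tau^3$. By (S3), the lifts to $T_xM$ of $z_1(w)$ and of $\exp_{x'}(\tau u'w)$ both lie within $C\tau^3$ of $u(\xi+\tau w)$. Consequently
\[
|W-u'w|\le C\tau^2 .
\]
Deform $c_w$ to the geodesic $\gamma'_w(t)=\exp_{x'}(tu'w)$ by straightening its corners and then changing $W$ linearly to $u'w$. Each point of the path travels a distance at most
\[
\ell(w)=C\tau^2+O(1)\sum_j|v_j-v_j^-|,\qquad\|\ell-C\tau^2\|_2=o(1).
\]

We claim that $|V(w)|\le\ell(w)$ whenever $\ell(w)\le\tau_0$. For each $t$, form a short loop as follows. Go from $\gamma_w(t)$ to $c_w(t)$ across the strip \eqref{eq:strip} and the homotopies from its arcs to their chords. Continue to $\gamma'_w(t)$ along the deformation above. Return to $\gamma_w(t)$ along $\sigma\mapsto\exp(tu^\sigma w)$. These loops depend continuously on $t$, and the loop at $t=0$ has zero chord. By (S2), so does the loop at $t=\pi/2$. Its first part is constant, so its second part has chord $V(w)$. This proves the claim.

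We may assume $C\tau_0\le\frac12$. Then $\ell>\tau_0$ only on a set of measure $o(1)$, and there we use \eqref{eq:V}. This proves \eqref{eq:step}.
\end{proof}

\section{Almost parallel fields and a Hopf map}\label{sec:hopf}

Fix a good point $p$ and a frame $u_0$ at $p$, and put $\Pi=\Pi_{u_0}$. Fix an integer $l=l(\Lambda)$ with $10/\sqrt{l-1}\le\tau_0$, and let
\[
\mathcal P=\{\xi=(\xi_1,\dots,\xi_l)\in(\R^n)^l:|\xi_j|\le\tau_0\}.
\]
Each $\xi\in\mathcal P$ determines a broken geodesic $c_\xi$ from $p$ and frames $u_j$ at its vertices. The $j$-th segment has initial vector $u_{j-1}\xi_j$, and $u_j$ is the parallel translate of $u_{j-1}$ along it. Write $x(\xi)$ for the endpoint of $c_\xi$. The goal of this section is to factor the endpoint map approximately through a sphere.

\begin{proposition}[Approximate path lifting]\label{prop:lift}
There are an integer $0\le N<2n$, continuous maps $\Phi:S^N\to M$ and $\lambda:\mathcal P\to S^N$, and a continuous field $\zeta(\xi)\in T_{x(\xi)}M$ such that
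\[
\exp\zeta(\xi)=\Phi(\lambda(\xi)),\qquad|\zeta(\xi)|\le\tau_0/4 .
\]
\end{proposition}

\subsection{The low eigenspace}

Let $V_j$ be the field \eqref{eq:V} from $\Pi_{u_{j-1}}$ to $\Pi_{u_j}$. Applying Proposition~\ref{prop:equator} $l$ times shows that $x(\xi)$ is good and $\|V_j\|_2=o(1)$, uniformly in $\xi$. The reversed velocity of the radial homotopy of $u_l$ is a unit field $\nu$ along $\Pi_{u_l}$. It satisfies $\exp(\frac\pi2\nu)\equiv x(\xi)$, and $\|\nabla\nu\|=o(1)$ by Lemma~\ref{lem:equality}(b).

Parallel transport $\nu$ backwards along the geodesics $V_l,\dots,V_1$. The result is a unit section $\nu_\xi$ of $\Pi^*TM$ that depends continuously on $\xi$. During the $j$-th transport, the derivative of $\nabla\nu$ is a curvature term of operator norm at most $C|V_j|$. Hence
\[
\delta:=\frac1n+\max_{\xi\in\mathcal P}\|\nabla\nu_\xi\|=o(1).
\]
Applying $\exp(\frac\pi2\,\cdot)$ during the transport gives
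\begin{equation}\label{eq:tracks}
\text{a homotopy from $x(\xi)$ to $\exp(\tfrac\pi2\nu_\xi)$ with tracks of length at most $C\textstyle\sum_j|V_j|$.}
\end{equation}

Let $\mathcal V$ be the span of the eigensections of $\nabla^*\nabla$ on $\Pi^*TM$ with eigenvalue at most $\delta m$. The squared $L^2$ distance from $\nu_\xi$ to $\mathcal V$ is at most $\|\nabla\nu_\xi\|^2/\delta\le\delta$. Let $S^N$ be the unit sphere of $\mathcal V$ in $L^2$, and let $\lambda(\xi)$ be the normalized orthogonal projection of $\nu_\xi$ to $\mathcal V$. Then $\lambda$ is continuous and
\begin{equation}\label{eq:projection}
\|\lambda(\xi)-\nu_\xi\|_2=o(1).
\end{equation}

\begin{lemma}\label{lem:dim}
We have $\dim\mathcal V\le n/(1-2\delta)^2$. In particular, $N<2n$.
\end{lemma}

\begin{proof}
Put $d=\dim\mathcal V$. Let $A(w):\mathcal V\to T_{\Pi(w)}M$ be evaluation at $w$, and put $T=(A^*A)^{1/2}$ and $\bar T=\int T$. Then $\int T^2=\Id$, so $0\le\bar T\le\Id$. The map $A\mapsto(A^*A)^{1/2}$ is $\sqrt2$-Lipschitz in the Hilbert--Schmidt norm \cite{AY}. By \eqref{eq:poincare},
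\[
d-|\bar T|^2=\int|T-\bar T|^2\le2\|\nabla A\|^2\le2\delta d .
\]
Since $T$ has rank at most $n$,
\[
(1-2\delta)d\le|\bar T|^2\le\int\tr T\le\sqrt n\int|T|\le\sqrt{nd}.\qedhere
\]
\end{proof}

Fix a smooth cutoff function $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,2]$ and $0$ on $[3,\infty)$. For $\nu\in S^N$ put
\[
\hat\nu=\chi(|\nu|)\nu,\qquad f_\nu=\exp_\Pi\bigl(\tfrac\pi2\hat\nu\bigr).
\]
The next lemma says that these geodesics refocus. The symbol $\mathbb E$ denotes the mean over all great two-spheres $S\subset\Sigma$.

\begin{lemma}\label{lem:focus}
Uniformly in $\nu\in S^N$, we have $\mathbb E\,\|d(f_\nu|_S)\|_{L^3(S)}^2=o(1)$.
\end{lemma}

\begin{proof}
We have $\|\nabla\nu\|^2\le\delta$. Kato's inequality and \eqref{eq:poincare} give $\||\nu|-1\|_2=o(1)$. Hence also $\|\nabla\hat\nu\|=o(1)$ and $\||\hat\nu|-1\|_2=o(1)$. Since $d\Pi$ has bounded operator norm, the Jacobi equation shows that the homotopy $\exp(t\hat\nu)$ is tame.

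Start this homotopy with the radial framing of $\Pi$. It is almost parallel and has $\|\theta-\iota\|=o(1)$, because $p$ is good. Proposition~\ref{prop:length} gives $\phi(U_t)\ge\cos t-o(1)$. Lemma~\ref{lem:equality} with $y=\cos$ then gives $\|df_\nu\|=o(1)$. Equivalently,
\begin{equation}\label{eq:L2}
\mathbb E\,\|d(f_\nu|_S)\|_{L^2(S)}^2=o(1).
\end{equation}

Apply \eqref{eq:bochner} to $\alpha=\nabla\nu$ along $\Pi$. We have $\|\dv\alpha\|_2\le\delta m$, and the curvature term is at most $Cm|\alpha|^2$ in absolute value. Also $|\nabla_i\alpha_j-\nabla_j\alpha_i|\le C|\nu|$. It follows that $\int|\nabla^2\nu|^2\le Cm^2$.

For a vector-valued bilinear form $B$ on $\R^m$, the fourth moments of a random orthonormal pair show that the mean squared norm of its restriction to a two-plane is at most $C(|B|^2+|\tr B|^2)/m^2$. Great spheres are totally geodesic, so $\mathbb E\|\nabla(\nu|_S)\|^2_{W^{1,2}(S)}\le C$. Now $|d(f_\nu|_S)|\le C(1+|\nabla(\nu|_S)|)$. The inequalities of Kato and Sobolev on $S$ give
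\[
\mathbb E\,\|d(f_\nu|_S)\|_{L^4(S)}^2\le C .
\]
Interpolation with \eqref{eq:L2} completes the proof.
\end{proof}

\subsection{Centers of almost constant maps}

Fix $r>0$, depending only on $\Lambda$ and sufficiently small compared with $\tau_0$.

\begin{definition}
A \emph{center} of a map $f:\Sigma\to M$ is a point $x$ together with a continuous map $b$ from an open subset of $\Sigma$ to $B_r(x)$, such that $\exp_xb=f$ and the following holds for a set of pairs $(w,w')$ of measure greater than $9/10$. The restriction of $f$ to the shortest arc from $w$ to $w'$ lifts to a path in $B_r(x)$ from $b(w)$ to $b(w')$.
\end{definition}

A family of centers is \emph{continuous} if $x$ is continuous in the parameter, and $b$ is jointly continuous on a jointly open domain.

Let $(x,b)$ and $(x',b')$ be centers of the same map. Let $g(w)$ be the chord of the path from $x$ to $x'$ that follows $b(w)$ and then the reverse of $b'(w)$. By (S2), $g(w)=g(w')$ for a set of pairs of measure greater than $4/5$. Hence $g$ takes one value on a set of measure greater than $4/5$. We call this value the \emph{link} from $x$ to $x'$. Its length is at most $2r$.

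For three centers, the three sets on which their links are attained have a common point. Thus the link from $x$ to $x''$ is the chord of the concatenated links through $x'$. Links also vary continuously in continuous families of centers. Indeed, a link is attained on a compact set of measure greater than $4/5$. For nearby parameters $g$ remains close to it on this set, and the new link is attained somewhere on the same set.

\begin{lemma}\label{lem:centers}
Every point of $S^N$ has a neighborhood on which the maps $f_\nu$ admit a continuous family of centers. Moreover, the points $x(\xi)$, $\xi\in\mathcal P$, underlie a continuous family of centers of the maps $f_{\lambda(\xi)}$.
\end{lemma}

\begin{proof}
There is $c=c(\Lambda)>0$ such that a smooth map $f:S^2\to M$ with $\|df\|_{L^3}<cr$ lifts to $B_r(f(w_0))$, with any prescribed $w_0$ going to the origin. To see this, lift $f$ over growing concentric caps. On caps no larger than a hemisphere, Morrey's inequality bounds the oscillation of the lift by $C\|df\|_{L^3}$. The lift therefore extends over the hemisphere. Lifts over two complementary hemispheres can be matched at one boundary point, and they then agree on the connected boundary.

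Three independent random points of $\Sigma$ span a random great two-sphere. By Lemma~\ref{lem:focus}, for each $\nu$ there is $w_0$ such that the sphere $S$ through $w_0,w,w'$ satisfies $\|d(f_\nu|_S)\|_{L^3}<cr$ for a set of pairs $(w,w')$ of measure greater than $9/10$. The same $w_0$ works for nearby $\nu$. Take $x=f_\nu(w_0)$. For $w\ne-w_0$, let $b(w)$ be the chord of the image of the arc from $w_0$ to $w$, whenever this image is $r$-short. This proves the first assertion.

For the second, put $\nu=\lambda(\xi)$. Continue the homotopy \eqref{eq:tracks} by interpolating linearly from $\nu_\xi$ to $\hat\nu$. This gives a homotopy from the constant map $x(\xi)$ to $f_\nu$, continuous in $\xi$. Its tracks have length at most
\[
\ell=C\Bigl(\sum_j|V_j|+|\nu_\xi-\hat\nu|\Bigr).
\]
By Proposition~\ref{prop:equator}, \eqref{eq:V} and \eqref{eq:projection}, we have $\|\ell\|_2=o(1)$ and $\|d\ell\|=O(1)$. The fundamental theorem of calculus bounds the mean over great circles of $\max\ell^2$ by $\|\ell\|_2^2+C\|\ell\|_2\|d\ell\|=o(1)$.

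Let $b(w)$ be the chord of the track of $w$, whenever that track is $r$-short. For all pairs $(w,w')$ outside a set of measure $o(1)$, we have $\ell<r$ on the whole great circle through them. There $b$ itself is the required lift.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Cover $S^N$ by finitely many of the neighborhoods in Lemma~\ref{lem:centers}, with centers $x_\alpha(\nu)$. Choose a subordinate partition of unity $\chi_\alpha$. Given any center $x$ of $f_\nu$, the links from $x$ to the $x_\alpha(\nu)$ are points of $B_{3r}(x)$. Let $\zeta$ be their center of mass in the pulled-back metric, with weights $\chi_\alpha(\nu)$, and put
\[
\Phi(\nu)=\exp_x\zeta .
\]
This point does not depend on $x$. The link to another center determines a local isometry between the two balls that commutes with the exponential maps. Since links compose, this isometry matches the two weighted configurations.

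Using $x=x_\alpha(\nu)$ shows that $\Phi$ is continuous. Using $x=x(\xi)$ for $\nu=\lambda(\xi)$ gives the continuous field $\zeta(\xi)$, with $|\zeta(\xi)|\le3r\le\tau_0/4$. The bound on $N$ is Lemma~\ref{lem:dim}.
\end{proof}

\section{Sectional--scalar pinching and integral cohomology}\label{sec:top}

Homology in this section has coefficients in an arbitrary field unless stated otherwise. Choose $q\in M$ not conjugate to $p$. Let $\Omega$ be the space of paths from $p$ to $q$, which is homotopy equivalent to the loop space of $M$. Replace $\Phi$ by the fibration
\[
\mathcal E=\{(\nu,c):\nu\in S^N,\ c:[0,1]\to M,\ c(0)=\Phi(\nu)\}\longrightarrow M,\qquad(\nu,c)\longmapsto c(1).
\]
Its total space is homotopy equivalent to $S^N$. Let $F$ be its fiber over $q$. Projection to $\nu$ is a fibration $F\to S^N$ whose fiber is homotopy equivalent to $\Omega$.

\subsection{The homology of the fiber}

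\begin{lemma}\label{lem:zero}
The map $H_j(\Omega)\to H_j(F)$ is zero for $N-n<j<2n$.
\end{lemma}

\begin{proof}
Let $Y=\{\xi\in\mathcal P:\xi_l=0,\ x(\xi)=q\}$, and map it to $\Omega$ by $\xi\mapsto c_\xi$. Since $\sec\ge1$, a geodesic longer than $3\pi$ has index at least $3(n-1)\ge2n$. By Morse theory \cite{Milnor}, the paths $c:[0,1]\to M$ with $\int_0^1|\dot c|^2dt\le100$ carry all homology of $\Omega$ in degrees below $2n$. Divide such a path into $l-1$ equal time intervals. Each piece has length at most $\tau_0$ and can be deformed to its chord. Thus $H_j(Y)\to H_j(\Omega)$ is onto for $j<2n$.

Let $\bar\zeta_\xi$ be the reverse of the geodesic $\zeta(\xi)$. The endpoint map $\mathcal P\to M$ has two lifts to $\mathcal E$:
\[
\alpha(\xi)=(\lambda(0),\bar\zeta_0*c_\xi),\qquad\beta(\xi)=(\lambda(\xi),\bar\zeta_\xi).
\]
They are homotopic through lifts. Indeed, if $\xi^t\in\mathcal P$ describes $c_\xi$ stopped at time $t$, use $(\lambda(\xi^t),\bar\zeta_{\xi^t}*c_\xi|_{[t,1]})$.

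Let $B$ be the closed ball of radius $\tau_0$ in $T_qM$. Embed $Y\times B$ in $\mathcal P$ by letting the last segment have initial vector $b\in B$. The endpoint is then $\exp_qb$. Let $\mathcal E'$ be the pullback of $\mathcal E$ to $B_{2\tau_0}(q)$, and let $\mathcal E'_*$ be its part over the complement of the origin. The lifts $\alpha,\beta$ give homotopic maps of pairs
\[
(Y\times B,Y\times\partial B)\longrightarrow(\mathcal E',\mathcal E'_*).
\]
A fibration over a ball is fiber homotopically trivial. By the K\"unneth formula, the map induced by $\alpha$ in degree $j+n$ is therefore the composite $H_j(Y)\to H_j(\Omega)\to H_j(F)$.

In $\beta$, shrink the geodesic $\bar\zeta_\xi$ to its initial point. Its endpoint moves in $B_{2\tau_0}(q)$ by at most $\tau_0/2$, so this is a homotopy of maps of pairs. It ends in the subspace of constant paths,
\[
X=\{(\nu,b)\in S^N\times B_{2\tau_0}(q):\Phi(\nu)=\exp_qb\}.
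\]
The projection $X\to S^N$ is a local homeomorphism, so $X$ is an $N$-manifold. Its homology relative to the open subset $\{b\ne0\}$ vanishes above degree $N$. Hence $\beta$ induces zero in degree $j+n>N$.
\end{proof}

\begin{proposition}\label{prop:bounded}
We have $N\ge n$ and $H_j(F)=0$ for all $j>N-n$. The Betti numbers of $\Omega$ form a bounded sequence.
\end{proposition}

\begin{proof}
The map $H_0(\Omega)\to H_0(F)$ is nonzero, so Lemma~\ref{lem:zero} gives $d:=N-n\ge0$. Consider the Wang sequence
\begin{equation}\label{eq:wang}
\cdots\to H_{j+1}(F)\to H_{j+1-N}(\Omega)\to H_j(\Omega)\to H_j(F)\to H_{j-N}(\Omega)\to\cdots .
\end{equation}
The map $H_j(\Omega)\to H_j(F)$ is onto for $j<N$. Since $N<2n$, Lemma~\ref{lem:zero} gives $H_j(F)=0$ for $d<j<N$.

Suppose $j\ge N$ is the least further degree with $H_j(F)\ne0$. In the Serre spectral sequence of $F\to\mathcal E\to M$, differentials into position $(0,j)$ come from the rows $j-n+1,\dots,j-1$. These rows vanish, so $H_j(F)$ injects into $H_j(S^N)$. Therefore $j=N$, and $H_N(F)\to H_N(S^N)$ is onto. This is the map $H_N(F)\to H_0(\Omega)$ in \eqref{eq:wang}. It follows that $H_i(\Omega)\cong H_i(F)=0$ for $d<i<N$.

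Let $d'\le d$ be maximal with $H_{d'}(\Omega)\ne0$. In the spectral sequence of the path fibration of $M$, the nonzero term $H_n(M)\otimes H_{d'}(\Omega)$ receives no differential. Its differentials land in the rows $d'+1,\dots,d'+n-1$, which vanish. This contradicts the contractibility of the path space.

Thus $H_j(F)=0$ for all $j>d$. By \eqref{eq:wang}, $H_j(\Omega)\cong H_{j+1-N}(\Omega)$ for $j>d$. Each of these groups has finite dimension because $M$ is closed and simply connected. Their dimensions are therefore bounded.
\end{proof}

\subsection{The classification and its corollaries}

We use the following theorem of McCleary \cite{McC}. If a simply connected finite complex has an $\mathbb F_p$-cohomology algebra that needs at least two generators, then the $\mathbb F_p$-Betti numbers of its loop space are unbounded.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose the theorem fails for some $\Lambda$. Take a sequence of counterexamples with $S_0\le1+\varepsilon$ and $\varepsilon\to0$. Every sectional curvature of $E$ is at most $\frac12\Scal(E)\le\frac12\varepsilon n(n-1)$. If $\varepsilon n(n-1)<6$, then $1\le\sec<4$, and $M$ is homeomorphic to a sphere by the theorem of Berger and Klingenberg \cite[Chapter~6]{CE}. Hence $n\to\infty$, and \eqref{eq:seq} holds.

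Proposition~\ref{prop:lift} holds for all but finitely many terms of the sequence. Fix such a term with $n>16$. Proposition~\ref{prop:bounded} applies to it over every field. By McCleary's theorem, $H^*(M;\mathbb F_p)$ has a single generator for every prime $p$. The generator has degree at least two, so no two consecutive cohomology groups are nonzero. The universal coefficient theorem shows that $H^*(M;\mathbb Z)$ has no torsion. The degree $a$ of the generator is then independent of $p$, and a generator $z$ of $H^a(M;\mathbb Z)$ generates the ring modulo every prime. Thus
\[
H^*(M;\mathbb Z)=\mathbb Z[z]/(z^{k+1}),\qquad ak=n .
\]

If $k=1$, then $M$ is a homotopy sphere, and it is homeomorphic to $S^n$ by Smale's theorem \cite{Smale}. If $k=2$, Adams's theorem on the Hopf invariant \cite{Adams} gives $n\le16$, which we have excluded. If $k\ge3$, then $a=2$ or $a=4$ by \cite[Corollary~4L.10]{Hatcher}. For $a=2$, cellular approximation of the classifying map of $z$ gives a map $M\to\mathbb{CP}^k$. It induces an isomorphism in cohomology and is therefore a homotopy equivalence. For $a=4$, the ring is that of $\mathbb{HP}^k$. In each case $M$ is not a counterexample.
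\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:sphere} and~\ref{cor:odd}]
Apart from $\mathbb{CP}^1=S^2$, the second and third alternatives of Theorem~\ref{thm:main} have even dimension and $b_4=1$. This proves Corollary~\ref{cor:sphere}.

In Corollary~\ref{cor:odd}, the universal cover is closed by Myers's theorem and satisfies \eqref{eq:hyp}. By Theorem~\ref{thm:main}, its integral cohomology has no torsion and vanishes in odd degrees below $n$. The real cohomology of $M$ injects into that of its cover. For even $n$ all odd Betti numbers of $M$ vanish, so $\chi(M)\ge1$.
\end{proof}

\section{The upper curvature bound and the remaining problem}\label{sec:open}

The proof gives no numerical value for $\varepsilon(\Lambda)$. It uses the upper curvature bound in \eqref{eq:alg1}, in the Lipschitz estimates for families of geodesics, and in the choice of a fixed scale for short paths. We know no example showing that the dependence on $\Lambda$ is necessary.

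\begin{conjecture}
The constant $\varepsilon(\Lambda)$ in Theorem~\ref{thm:main} can be chosen independently of $\Lambda$.
\end{conjecture}

Two further questions remain. The first is whether $S_0\le1+\varepsilon$ can be replaced by the pointwise inequality $S_0\le(1+\varepsilon)K_{\min}$. Proposition~\ref{prop:equator} compares two lengths that both equal $\pi/2$, and this uses one curvature scale on all of $M$. The second is whether the manifolds in Theorem~\ref{thm:main} are diffeomorphic to their models. The map $\Phi$ is built from $L^2$ estimates, which give no control of its differential.

\begin{thebibliography}{99}
\bibitem{AM} U.~Abresch and W.~T.~Meyer, \emph{A sphere theorem with a pinching constant below $1/4$}, J. Differential Geom. \textbf{44} (1996), 214--261.
\bibitem{Adams} J.~F.~Adams, \emph{On the non-existence of elements of Hopf invariant one}, Ann. of Math. \textbf{72} (1960), 20--104.
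\bibitem{AY} H.~Araki and S.~Yamagami, \emph{An inequality for Hilbert--Schmidt norm}, Comm. Math. Phys. \textbf{81} (1981), 89--96.
\bibitem{Berger} M.~Berger, \emph{Sur les vari\'et\'es riemanniennes pinc\'ees juste au-dessous de $1/4$}, Ann. Inst. Fourier \textbf{33} (1983), no.~2, 135--150.
\bibitem{Browder} W.~Browder, \emph{Higher torsion in $H$-spaces}, Trans. Amer. Math. Soc. \textbf{108} (1963), 353--375.
\bibitem{BK} P.~Buser and H.~Karcher, \emph{Gromov's almost flat manifolds}, Ast\'erisque \textbf{81} (1981).
\bibitem{CE} J.~Cheeger and D.~G.~Ebin, \emph{Comparison theorems in Riemannian geometry}, North-Holland, 1975.
\bibitem{Dur} O.~Durumeric, \emph{A generalization of Berger's almost $\frac14$-pinched manifolds theorem. I}, Bull. Amer. Math. Soc. \textbf{12} (1985), 260--264.
\bibitem{Esch} J.-H.~Eschenburg, \emph{Local convexity and nonnegative curvature---Gromov's proof of the sphere theorem}, Invent. Math. \textbf{84} (1986), 507--522.
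\bibitem{Ge} J.~Ge, \emph{Sharp Weitzenb\"ock and PIC2 estimates from sectional-scalar curvature pinching}, arXiv:2607.18216.
\bibitem{GX} J.-R.~Gu and H.-W.~Xu, \emph{The sphere theorems for manifolds with positive scalar curvature}, J. Differential Geom. \textbf{92} (2012), 507--545.
\bibitem{Hatcher} A.~Hatcher, \emph{Algebraic topology}, Cambridge University Press, 2002.
\bibitem{Karcher} H.~Karcher, \emph{Riemannian center of mass and mollifier smoothing}, Comm. Pure Appl. Math. \textbf{30} (1977), 509--541.
\bibitem{Li} X.~Li, \emph{Sectional curvature, isotropic curvature, and Yau's pinching problem}, arXiv:2508.21661.
\bibitem{LMP} X.~Li, E.~Matinpour and P.~Petersen, \emph{Yau's pinching problem and vanishing of Betti numbers}, arXiv:2611.27950.
\bibitem{McC} J.~McCleary, \emph{On the mod $p$ Betti numbers of loop spaces}, Invent. Math. \textbf{87} (1987), 643--654.
\bibitem{Mem} Y.~Memarian, \emph{Measure concentration and the topology of positively-curved Riemannian manifolds}, arXiv:1402.4947.
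\bibitem{Milnor} J.~Milnor, \emph{Morse theory}, Ann. of Math. Studies 51, Princeton University Press, 1963.
\bibitem{Ruh} E.~A.~Ruh, \emph{Curvature and differentiable structure on spheres}, Comment. Math. Helv. \textbf{46} (1971), 127--136.
\bibitem{Smale} S.~Smale, \emph{Generalized Poincar\'e's conjecture in dimensions greater than four}, Ann. of Math. \textbf{74} (1961), 391--406.
\bibitem{XG} H.-W.~Xu and J.-R.~Gu, \emph{Rigidity of Einstein manifolds with positive scalar curvature}, Math. Ann. \textbf{358} (2014), 169--193.
\bibitem{Yau} S.-T.~Yau, \emph{Open problems in geometry}, Proc. Sympos. Pure Math. \textbf{54}, Part~1, Amer. Math. Soc., 1993, 1--28.
\bibitem{Zhang} S.~Zhang, \emph{Weitzenb\"ock curvature estimates in arbitrary degree and sectional--scalar curvature pinching}, arXiv:2611.30479.
\end{thebibliography}
\end{document}
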